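# Conformal invariance, surface exponents and Casimir amplitude of the critical O(∞) model in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $O(N)$ ferromagnet in the limit $N\to\infty$, at the bulk critical temperature, on subsets of a three-dimensional lattice with free boundary. We prove that the spin correlation and the energy density in a domain have scaling limits which are independent of the lattice and covariant under Möbius transformations.

As one application, we establish on $\mathbb Z^3$ the surface behaviour predicted by Bray and Moore in 1977, with pure power laws. We also prove that the critical Casimir amplitude of a slab exists and is negative.

## 1 Introduction

We consider classical $O(N)$ spins on discretizations of a three-dimensional domain. We let $N$ tend to infinity first, and then ask how the critical correlations depend on the shape of the domain as the mesh tends to $0$.

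More precisely, fix a lattice $\mathbb L\subset\mathbb R^3$ of covolume $1$. Fix an even, finitely supported function $J\ge0$ on $\mathbb L\setminus\{0\}$ whose support generates $\mathbb L$. After a linear change of coordinates and a rescaling of $J$, we may assume that $\frac12\sum_eJ(e)(e\cdot\xi)^2=|\xi|^2$ for all $\xi$. Put $|J|=\sum_eJ(e)$ and
$$Lf(x)=\sum_eJ(e)\big(f(x)-f(x+e)\big).$$
By [LL, Theorem 4.3.1], the Green function $g$ of $L$ satisfies
$$g(x,y)=\Gamma(x,y)+O(|x-y|^{-3}),\qquad \Gamma(x,y):=\frac1{4\pi|x-y|}.\tag{1.1}$$
The bulk critical inverse temperature at $N=\infty$ is $\beta_c:=g(0,0)$, see Stanley [St] and Kac–Thompson [KT].

For a finite $\Lambda\subset\mathbb L$, weight independent uniform spins $\sigma_x\in S^{N-1}$ by
$$\exp\Big(\frac{\beta_cN}2\sum_{x,y\in\Lambda}J(x-y)\,\sigma_x\cdot\sigma_y\Big),$$
and let $Z_{\Lambda,N}$ be the partition function. We define
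$$G_\Lambda(x,y)=\beta_c\lim_{N\to\infty}\mathbb E[\sigma_x\cdot\sigma_y],\qquad F(\Lambda)=\lim_{N\to\infty}\frac1N\log Z_{\Lambda,N}.$$
The energy density, minus its bulk value, is
$$V_\Lambda(x)=\beta_c^{-1}\sum_{y\in\Lambda}J(x-y)G_\Lambda(x,y)-\big(|J|-\beta_c^{-1}\big).$$

As observed by Knops [Kn] (cf. Appendix A), the pair $(G_\Lambda,V_\Lambda)$ is characterized by the *gap equation*
$$G_\Lambda=(L+V_\Lambda)^{-1}\ \text{ is positive definite on }\ell^2(\Lambda),\qquad G_\Lambda(x,x)=\beta_c\ \text{ for all }x\in\Lambda.\tag{1.2}$$
On a torus, $V_\Lambda$ is constant and the model is solved by Fourier transform, see Aru–Korzhenkova [AK] for a recent treatment. With a boundary, (1.2) is a nonlinear and nonlocal system with one unknown per site. We will see that $G_\Lambda$ and $V_\Lambda$ increase with $\Lambda$. For infinite $\Lambda$, we define them as monotone limits.

Let $\Omega$ be an open subset of $S^3=\mathbb R^3\cup\{\infty\}$. We say that sets $\Lambda_n\subset\mathbb L$ *approximate* $\Omega$ if

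- (i) for any compact $K\subset\Omega\cap\mathbb R^3$, we have $\mathbb L\cap nK\subset\Lambda_n$ for large $n$;
- (ii) for any open $O\subset S^3$ containing $\overline\Omega$, we have $\Lambda_n\subset nO$ for large $n$.

We say that $\Omega$ satisfies the *exterior ball condition* if $\partial\Omega\neq\emptyset$ and every point of $\partial\Omega$ lies on the boundary of a spherical ball of a fixed radius, disjoint from $\Omega$. Examples are bounded $C^{1,1}$ domains, bounded convex domains, half-spaces and slabs. A bounded $\Omega$ is *strictly star-shaped* if, for some choice of origin, $\overline\Omega\subset\lambda\Omega$ for all $\lambda>1$. This allows re-entrant edges and corners.

We write $[x]$ for the point of $\mathbb L$ whose cell contains $x$, and $\bar y=(y_1,y_2,-y_3)$. Our main result is

**Theorem 1.1.** *To every open $\Omega\subset S^3$ one can attach functions $G_\Omega$, $V_\Omega$, independent of $\mathbb L$ and $J$, with the following properties.*

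1. *Suppose that $\Omega$ satisfies the exterior ball condition or is strictly star-shaped, and that $\Lambda_n$ approximate $\Omega$. Then, locally uniformly for distinct $x,y\in\Omega\cap\mathbb R^3$,*
$$nG_{\Lambda_n}([nx],[ny])\to G_\Omega(x,y),\qquad n^2V_{\Lambda_n}([nx])\to V_\Omega(x).$$
2. *For any Möbius transformation $\varphi$, with dilation factor $|\varphi'|$,*
$$G_\Omega(x,y)=|\varphi'(x)|^{1/2}|\varphi'(y)|^{1/2}G_{\varphi\Omega}(\varphi x,\varphi y),\qquad V_\Omega(x)=|\varphi'(x)|^2V_{\varphi\Omega}(\varphi x).$$
3. *For the half-space $\mathbb R^3_+=\{x_3>0\}$, we have*
$$G_{\mathbb R^3_+}(x,y)=G^*(x,y):=\frac{\sqrt{x_3y_3}}{2\pi|x-y|\,|x-\bar y|},\qquad V_{\mathbb R^3_+}(x)=-\frac1{4x_3^2}.$$

**Remark 1.2.** a) The half-space formulas are due to Bray–Moore [BM], who found them as a scale-invariant solution of the continuum gap equation. Their interpretation through conformal field theory and hyperbolic space was developed by McAvity–Osborn [MO] and Giombi–Khanchandani [GK]. These works start from the continuum theory and do not prove that the lattice model converges to it. To our knowledge, Theorem 1.1 is the first such convergence result, even for the half-space.

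b) Cabrera–De Polsi–Rançon–Wschebor [CDRW] recently derived the conformal Ward identities of the large-$N$ fixed point in the bulk, within the functional renormalization group. For rotation invariance of bulk two-point functions at finite $N$, see Qiu [Q]. We make no claim about finite $N$.

c) The limit is not the Dirichlet free field, for which the potential vanishes. The weights $\frac12$ and $2$ are the bulk scaling dimensions of the spin and of the energy at $N=\infty$.

Now let $\mathbb L=\mathbb Z^3$ with nearest-neighbour interaction, and put $\mathbb H=\mathbb Z^2\times\{1,2,\dots\}$. The next result holds up to the first layer of spins.

**Theorem 1.3.** *We have $V_{\mathbb H}(x)\sim-1/(4x_3^2)$ as $x_3\to\infty$. Moreover, there is a positive sequence $h(z)\sim\sqrt z$ such that, uniformly in $x,y\in\mathbb H$, as $|x-y|\to\infty$,*
$$G_{\mathbb H}(x,y)=(1+o(1))\,\frac{h(x_3)h(y_3)}{2\pi|x-y|\,|x-\bar y|}.\tag{1.3}$$

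**Remark 1.4.** Thus correlations decay like $|x-y|^{-2}$ along the surface, and like $|x-y|^{-3/2}$ from the surface into the bulk. These are the exponents $\eta_\parallel=1$ and $\eta_\perp=\frac12$ of [BM]. For the Dirichlet free field, the two powers are $-3$ and $-2$. The semi-infinite problem was further studied by asymptotic and numerical methods by Garanin [Ga], and by inverse scattering in the continuum by Rutkevich–Diehl [RD].

Finally, let $f(\ell)=\lim_{M\to\infty}M^{-2}F(\{1,\dots,M\}^2\times\{1,\dots,\ell\})$. For the slab $\mathcal S=\{0<x_3<1\}$, put
$$A(|p|)=\int_{\mathbb R^2}G_{\mathcal S}\big((\xi,\tfrac12),(0,\tfrac12)\big)e^{-ip\cdot\xi}\,d\xi .$$

**Theorem 1.5.** *The function $A$ is positive and bounded, and*
$$\Delta_C:=-\frac1{32\pi}\int_0^\infty\frac{(1-2pA(p))^2}{A(p)}\,p\,dp$$
*is finite and strictly negative. There are constants $f_b,f_s$ such that, as $\ell\to\infty$,*
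$$f(\ell+1)-f(\ell)=f_b+\frac{2\Delta_C+o(1)}{\ell^3},\qquad f(\ell)=\ell f_b+f_s-\frac{\Delta_C+o(1)}{\ell^2}.$$

**Remark 1.6.** The number $\Delta_C$ is the critical Casimir amplitude. Its existence was predicted by finite-size scaling. Diehl et al. [D+] obtained $\Delta_C\approx-0.01077$ by solving (1.2) numerically for growing $\ell$ and extrapolating, see also Dantchev–Bergknoff–Rudnick [DBR].

Let us indicate the idea of the proof. We never solve (1.2). Instead, we discretize a *given* continuum potential. The diagonal of its lattice Green function is $\beta_c+m/n+o(1/n)$, where $\beta_c$ carries the whole local lattice contribution and $m$ is a conformally covariant quantity. By a comparison principle, potentials with $m<0$ give lower barriers and potentials with $m>0$ give upper barriers. Round balls serve as model spaces near the boundary. The use of barriers is in the spirit of Loewner–Nirenberg [LN] and Barles–Souganidis [BS].

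In Section 2, we prove Theorem 1.1 modulo several statements on Green functions, which are established in Section 3. Section 4 treats layered geometries and contains the proofs of Theorems 1.3, 1.5. Appendix A recalls the limit $N\to\infty$.

**Notation.** We put $\langle x\rangle=(1+|x|^2)^{1/2}$. Lattice operators are restricted to subsets by taking principal submatrices, and inequalities between Green functions are pointwise. The positive constants $c,C$ may change from line to line.

## 2 Scaling limit in a domain

Our aim in this section is Theorem 1.1. Section 2.1 states the comparison principle, Section 2.2 constructs $G_\Omega$, and Section 2.3 proves the convergence.

### 2.1 The comparison principle

Let $\Lambda$ be finite and $\rho:\Lambda\to(0,\infty)$. There is exactly one potential $V[\rho]$ such that $G[\rho]:=(L+V[\rho])^{-1}$ is positive definite on $\ell^2(\Lambda)$ and has diagonal $\rho$. It depends smoothly on $\rho$, see Appendix A. In Section 3.1, we prove

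**Theorem 2.1.** *Let $\rho'$, $\rho$ be positive functions on finite sets $\Lambda'\subset\Lambda$, with $\rho'\le\rho$ on $\Lambda'$. Then $0\le G[\rho']\le G[\rho]$ on $\Lambda'\times\Lambda'$. If $\rho'(x)=\rho(x)$, then $V[\rho'](x)\le V[\rho](x)$.*

In particular, $G_\Lambda$ and $V_\Lambda$ increase with $\Lambda$. For $W:\mathbb L\to\mathbb R$ with $L+W\ge cL$ as quadratic forms, let $G^W$ be the increasing limit of the inverses of $L+W$ on finite sets.

**Corollary 2.2.** *a) If $G^W(x,x)\ge\beta_c$ for all $x\in\Lambda$, then $G_\Lambda\le G^W$.*

*b) We have $G_\Lambda\le g$ and $-C\operatorname{dist}(x,\mathbb L\setminus\Lambda)^{-2}\le V_\Lambda(x)\le0$.*

*Proof.* We may assume that $\Lambda$ is finite. Let $\rho_B$ be the diagonal of the inverse of $L+W$ on a finite $B\supset\Lambda$. Apply Theorem 2.1 to $\rho_B$ and $\rho'=\min(\beta_c,\rho_B)|_\Lambda$, and let $B\uparrow\mathbb L$. Since $\rho'\to\beta_c$, we get a). For $W=0$ we have $\rho'=\rho_B|_\Lambda$, so we also get $V_\Lambda\le0$.

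Now let $d=\operatorname{dist}(x,\mathbb L\setminus\Lambda)$, and let $B$ be the lattice ball of radius $d/4$ around $x$. For $y\in B$ we have $B+x-y\subset\Lambda$, hence $V_B(y)\le V_\Lambda(x)$. So $L$ plus the constant $V_\Lambda(x)$ is positive definite on $B$. The lowest eigenvalue of $L$ on $B$ is at most $Cd^{-2}$, which gives the lower bound. ∎

For infinite $\Lambda$, the monotone limits are therefore finite. They satisfy $(L+V_\Lambda)G_\Lambda=\mathrm{Id}$ and $G_\Lambda(x,x)=\beta_c$.

### 2.2 Green functions and their mass

Let $U\subset\mathbb R^3$ be open and $W\in L^\infty_{loc}(U)$. A *fundamental solution* for $W$ is a symmetric function $G\ge0$ such that $G-\Gamma$ is continuous on $U\times U$ and $(-\Delta+W)G(\cdot,y)=\delta_y$. Its *mass* is
$$m(x)=(G-\Gamma)(x,x).$$

We use the following classical facts. If a fundamental solution exists, then $-\Delta+W$ is positive definite on $H^1_0(U')$ for every smooth $U'\Subset U$. As $U'\uparrow U$, the Dirichlet Green functions increase to the smallest fundamental solution, the *Green function* $G^W_U$. Removing a point from $U$ does not change $G^W_U$.

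**Definition 2.3.** A pair $(U,W)$ is *admissible* if $G_U^W$ exists and its mass is nonpositive. For open $\Omega\subset S^3$, we let $G_\Omega$ be the supremum of $G^W_U$, extended by zero, over the admissible pairs with $U\subset\Omega$.

A Möbius transformation $\varphi$ acts by
$$G\mapsto|\varphi'(x)|^{1/2}|\varphi'(y)|^{1/2}G(\varphi x,\varphi y),\qquad W\mapsto|\varphi'|^2\,W\circ\varphi .$$
This action preserves $\Gamma$, fundamental solutions and Green functions, and it sends $m$ to $|\varphi'|\,m\circ\varphi$. So it preserves admissibility, and $G_\Omega$ has the covariance stated in Theorem 1.1.

Our model potentials on $\mathbb R^3_+$ are $W_\kappa=-(\frac14+\kappa^2)x_3^{-2}$.

**Lemma 2.4.** *a) The Green function of $W_0$ on $\mathbb R^3_+$ is $G^*$, and its mass is zero.*

*b) For any compact $K\subset\mathbb R^3_+$, there are balls $U_s\Subset\mathbb R^3_+$ and numbers $\kappa_s$ such that the Green function of $W_{\kappa_s}$ on $U_s$ has positive mass on $K$ and tends to $G^*$ on $K\times K$ as $s\to\infty$.*

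*Proof.* Let $\Delta_{hyp}$ be the hyperbolic Laplacian and $r$ the hyperbolic distance from $x$ to $y$. We have
$$-\Delta+W_\kappa=x_3^{-5/2}(-\Delta_{hyp}-1-\kappa^2)\,x_3^{1/2},$$
$$\Gamma=\frac{(x_3y_3)^{-1/2}}{8\pi\sinh(r/2)},\qquad G^*=\frac{(x_3y_3)^{-1/2}}{4\pi\sinh r}=\frac{\Gamma}{\cosh(r/2)}.\tag{2.1}$$
Consider the hyperbolic ball of radius $s<\pi/\kappa$ centred at $y$. Its lowest Dirichlet eigenvalue is $1+\pi^2/s^2$. The Green function of $W_\kappa$ on it, with pole $y$, is
$$G^*(x,y)\big(\cos\kappa r-\cot(\kappa s)\sin\kappa r\big),$$
and the mass at $y$ is $-\kappa\cot(\kappa s)/(4\pi y_3)$. For $\kappa=0$, the bracket is $1-r/s$, which gives a).

For b), let $K$ lie within hyperbolic distance $d$ of a point $o$. Let $U_s$ be the hyperbolic ball of radius $s>3d$ around $o$, and put $\kappa_s=3\pi/(4s)$. For $y\in K$, the ball $U_s$ lies between the balls of radii $s\pm d$ around $y$. Since $\kappa_s(s\pm d)\in(\pi/2,\pi)$ tends to $3\pi/4$, the claim follows from the domain monotonicity of Green functions. ∎

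A *round ball* is a Möbius image $D$ of $\mathbb R^3_+$. We denote by $G^*_D$ the corresponding transform of $G^*$.

Let $\mathcal W$ be the set of potentials on $\mathbb R^3$ with $|W|\le C\langle x\rangle^{-4}$ and $-\Delta+W\ge c(-\Delta)$ as quadratic forms, for some $c,C$. Since $|\varphi'(x)|\asymp\langle\varphi x\rangle^2/\langle x\rangle^2$, the set $\mathcal W$ is Möbius invariant. We write $G^W=G^W_{\mathbb R^3}$ for $W\in\mathcal W$.

### 2.3 Barriers, a proof of Theorem 1.1

We will need four statements, whose proofs are deferred to Section 3. The first two concern compactness.

**Proposition 2.5.** *Let $U\subset\mathbb R^3$ be open, and let $\Lambda_n$ satisfy (i) for $U$. Let $G_n$ be symmetric kernels on $\Lambda_n$ with $0\le G_n\le g$ and $(L+W_n)G_n=\mathrm{Id}$. Suppose that the functions $n^2W_n([n\,\cdot])$ are uniformly bounded on compact subsets of $U$. Then, along a subsequence, they converge weakly to some $W$, and*
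$$n(G_n-g)([nx],[ny])\to(G-\Gamma)(x,y)$$
*locally uniformly on $U\times U$, where $G$ is a fundamental solution for $W$.*

**Proposition 2.6.** *Fix an open $U$, a compact $K\subset U$ and $M>0$. Consider all fundamental solutions $G\le\Gamma$ on $U$ with zero mass and with potential $|V|\le M$. Then the pairs $(G-\Gamma,V)$ form a precompact subset of $C(K\times K)\times C(K)$.*

The other two allow us to bring continuum potentials to the lattice.

**Lemma 2.7.** *Let $U$ be bounded and smooth, let $W\in L^\infty(U)$, and suppose that $-\Delta+W$ is positive definite on $H^1_0(U)$. Put $W^\tau=W1_U+\tau\langle x\rangle^{-4}1_{\mathbb R^3\setminus U}$. Then $W^\tau\in\mathcal W$ for large $\tau$, and $G^{W^\tau}-G_U^W\downarrow0$ locally uniformly on $U\times U$ as $\tau\to\infty$.*

**Proposition 2.8.** *For $W\in\mathcal W$, put $W_n(x)=n\int_{[ny]=x}W(y)\,dy$. Then $L+W_n\ge cL$ for large $n$, and*
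$$\sup_{x,y\in\mathbb R^3}\langle x\rangle\langle y\rangle\,\big|n(G^{W_n}-g)([nx],[ny])-(G^W-\Gamma)(x,y)\big|\to0.$$

We now construct the lower and the upper barriers.

**Lemma 2.9.** *If $\Lambda_n$ satisfy (i) for $\Omega$, then $\liminf nG_{\Lambda_n}([nx],[ny])\ge G_\Omega(x,y)$.*

*Proof.* Let $(U,W)$ be admissible with $U\subset\Omega$, and take smooth sets $U_1\Subset U_2\Subset U$. By the strong maximum principle, the mass of $G^W_{U_2}$ is negative on $\overline{U}_1$. Apply Lemma 2.7 to $U_2$, and fix $\tau$ so that the mass of $G^{W^\tau}$ is still negative on $\overline U_1$. By Proposition 2.8, the diagonal of $G^{W^\tau_n}$ is smaller than $\beta_c$ on $\mathbb L\cap nU_1$ for large $n$.

Let $G_n$ be the inverse of $L+W_n^\tau$ on $\mathbb L\cap nU_1$. Since $G_n\le G^{W_n^\tau}$, Theorem 2.1 gives $G_n\le G_{\Lambda_n}\le g$. By Proposition 2.5, every subsequential limit of $nG_n$ is a fundamental solution for $W$ on $U_1$, and so it is at least $G^W_{U_1}$. It remains to let $U_1\uparrow U$ and take the supremum over $(U,W)$. ∎

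**Lemma 2.10.** *If $\Lambda_n$ satisfy (ii) for $\Omega$, and $\Omega$ lies in a round ball $D$, then $\limsup nG_{\Lambda_n}([nx],[ny])\le G^*_D(x,y)$.*

*Proof.* As $G^*_D$ depends continuously on $D$, we may enlarge $D$ and assume that $\overline\Omega\subset O\Subset D$ with $O$ open. Let $\varphi$ map $D$ onto $\mathbb R^3_+$. Apply Lemma 2.4b) to $K=\varphi(\overline O)$, then Lemma 2.7, and pull the resulting potential back by $\varphi$.

We obtain $W\in\mathcal W$ such that $G^W(x,y)$ is as close to $G^*_D(x,y)$ as we wish, and whose mass is at least $c\langle\cdot\rangle^{-2}$ on $O$. By Proposition 2.8, for large $n$ the diagonal of $G^{W_n}$ exceeds $\beta_c$ on all of $\Lambda_n$. So $G_{\Lambda_n}\le G^{W_n}$ by Corollary 2.2a), and Proposition 2.8 finishes the proof. ∎

The main step is to show that the upper barriers leave no freedom in the boundary behaviour of the limit.

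**Proposition 2.11.** *Suppose that $\Omega$ satisfies the exterior ball condition and that $\Lambda_n$ approximate $\Omega$. Then $G_\Omega\le\Gamma$ is a fundamental solution with zero mass for some potential $V_\Omega$ with $|V_\Omega|\le C\operatorname{dist}(\cdot,\partial\Omega)^{-2}$. Moreover, $nG_{\Lambda_n}\to G_\Omega$ and $n^2V_{\Lambda_n}\to V_\Omega$ in the sense of Proposition 2.5.*

*Proof.* By Corollary 2.2b), Proposition 2.5 applies on $U=\Omega\setminus\{\infty\}$. Let $(G,V)$ be a subsequential limit. Then $G\le\Gamma$, the potential obeys the stated bound, and the mass vanishes because $G_{\Lambda_n}(x,x)=g(x,x)$. By Lemma 2.9, $G\ge G_\Omega$. It suffices to prove that
$$G=G_U^V.\tag{2.2}$$
Indeed, $(U,V)$ is then admissible, so that $G=G_\Omega$, and $G$ determines $V$.

By Lemma 2.10, $G\le G^*_D$ for every round ball $D\supset\Omega$. This property and (2.2) are Möbius invariant. So we may assume that $\Omega$ is bounded, that it has exterior Euclidean balls of radius $r_0$, and that $U$ is $\Omega$ with at most one point $q$ removed.

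Put $d(x)=\operatorname{dist}(x,\partial\Omega)$ and fix $y\in U$. Let $B(b,r_0)$ be the exterior ball at a boundary point nearest to $x$, and let $D$ be the complement of its closure. By (2.1),
$$G(x,y)\le G^*_D(x,y)\le\Gamma(x,y)\,\frac{\big(|x-b|^2-r_0^2\big)^{1/2}\big(|y-b|^2-r_0^2\big)^{1/2}}{r_0|x-y|}.$$
Hence $v=G(\cdot,y)-G^V_U(\cdot,y)$ is a bounded nonnegative solution of $(-\Delta+V)v=0$ on $U$, with $v^2\le Cd$.

Let $Y_r$ be the $r$-neighbourhood of the set of centres of the exterior balls. Contracting each Voronoi cell towards its centre gives $|Y_{\lambda r}|\le\lambda^3|Y_r|$ for $\lambda\ge1$. Since $\{x\in\Omega:d(x)<\delta\}\subset Y_{r_0+\delta}\setminus Y_{r_0}$, this set has volume $O(\delta)$.

Let $\chi_\delta$ equal $0$ for $d<\delta^2$, equal $1$ for $d>\delta$, and be affine in $\log d$ in between. Multiply it by a standard cutoff at scale $\delta$ around $q$. A dyadic decomposition gives
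$$\int v^2|\nabla\chi_\delta|^2\le\frac C{|\log\delta|}+C\delta .$$
As $v$ is a solution, the left-hand side equals $\int|\nabla(\chi_\delta v)|^2+V(\chi_\delta v)^2$. So, for $0\le\phi\in C_c^\infty(U)$, the Cauchy–Schwarz inequality for this form gives
$$\Big(\int\phi\,\chi_\delta v\Big)^2\le\iint G_U^V(x,x')\phi(x)\phi(x')\,dx\,dx'\cdot\int v^2|\nabla\chi_\delta|^2\to0 .$$
Thus $v=0$, which is (2.2). This last argument is the classical one from criticality theory, cf. [PT]. ∎

*Proof of Theorem 1.1.* Let $\Omega$ be any open set, and exhaust $\Omega\cap\mathbb R^3$ by smooth bounded sets $U_k$. By Definition 2.3, $G_{U_k}\uparrow G_\Omega$. By Propositions 2.11 and 2.6, $G_\Omega$ is a fundamental solution with zero mass for a continuous potential $V_\Omega$, and $V_{U_k}\to V_\Omega$ locally uniformly. The covariance of $G_\Omega$ implies that of $V_\Omega$, which proves part 2. Part 3 follows from Lemmas 2.4a), 2.9 and 2.10.

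Now let $\Omega$ be as in part 1, and let $O_k$ be a decreasing basis of smooth neighbourhoods of $\overline\Omega$ in $S^3$. We claim that $G_{O_k}\downarrow G_\Omega$ on $\Omega\times\Omega$.

If $\Omega$ satisfies the exterior ball condition, apply Proposition 2.11 to each $O_k$, and then to the sets $\mathbb L\cap nO_{k(n)}$ with $k(n)\to\infty$ slowly enough. These sets approximate $\Omega$, and the claim follows. If $\Omega$ is strictly star-shaped, then for $\lambda>1$ and large $k$,
$$G_\Omega(x,y)\le G_{O_k}(x,y)\le\lambda^{-1}G_\Omega(x/\lambda,y/\lambda),$$
and we let $\lambda\to1$. In both cases, Proposition 2.6 gives also $V_{O_k}\to V_\Omega$ locally uniformly on $\Omega\cap\mathbb R^3$.

For fixed $k$ and large $n$, we have $\mathbb L\cap nU_k\subset\Lambda_n\subset\mathbb L\cap nO_k$. So monotonicity and Proposition 2.11 give the convergence of $nG_{\Lambda_n}$.

For the energy density, let $x_n\to x\in\Omega\cap\mathbb R^3$. For small $\delta$, large $n$ and all $e\in\mathbb L$ with $|e|\le\delta n$, we have $\Lambda_n+e\subset nO_k$. Hence
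$$V_{\Lambda_n}([nx_n])\le V_{\mathbb L\cap nO_k}([nx_n]+e).$$
Average over $e$ and use the weak convergence from Proposition 2.11. Letting $\delta\to0$ and then $k\to\infty$, we get $\limsup n^2V_{\Lambda_n}([nx_n])\le V_\Omega(x)$. The same argument with $U_k$ gives the opposite bound for the lower limit. ∎

## 3 Green functions on the lattice and in the continuum

This section supplies the proofs omitted from Section 2.

### 3.1 Hadamard squares, a proof of Theorem 2.1

Let $M=L+V$ be positive definite on a finite set $\Lambda$, and put $G=M^{-1}$. The off-diagonal entries of $M$ are nonpositive, so $M$ and its principal submatrices have inverses with nonnegative entries. The matrix $K(x,y)=G(x,y)^2$ is positive definite by Schur's theorem.

Part b) of the next lemma is a theorem of Chen [Ch]. The lemma belongs to the theory of Hadamard powers of potentials of Dellacherie–Martínez–San Martín [DMS]. We include a short proof.

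**Lemma 3.1.** *a) If $h\ge0$ and $Mh\ge0$, then $K^{-1}(h^2)\ge0$.*

*b) We have $K^{-1}(x,z)\le0$ for $x\ne z$.*

*Proof.* Let $h$ be as in a), and let $S\subset\Lambda$. Let $\mu$ minimize $\langle\mu,K\mu\rangle-2\langle\mu,h^2\rangle$ among nonnegative functions supported in $S$. Then $K\mu\ge h^2$ on $S$, with equality on $\operatorname{supp}\mu$.

The function $u=(K\mu)^{1/2}$ is the Euclidean norm of the vector $(\mu(a)^{1/2}G(\cdot,a))_a$, which is annihilated by $M$ outside $\operatorname{supp}\mu$. By the triangle inequality, $Mu\le0$ there. Since $u=h$ on $\operatorname{supp}\mu$, the maximum principle gives $u\le h$ everywhere. So $K\mu\le h^2$ on $\Lambda$, with equality on $S$.

The choice $S=\Lambda$ gives a). For $S=\Lambda\setminus\{z\}$ and $h=G(\cdot,z)$, we get $K(\delta_z-\mu)=c\,\delta_z$ with $c=\langle\delta_z-\mu,K(\delta_z-\mu)\rangle>0$. This gives b). ∎

*Proof of Theorem 2.1.* Suppose first that $\Lambda'=\Lambda$. The differential of $V\mapsto\rho$ is $-K$, so
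$$\frac{\partial V(x)}{\partial\rho(z)}=-K^{-1}(x,z),\qquad\frac{\partial G(x,y)}{\partial\rho(z)}=K^{-1}\big(G(x,\cdot)G(y,\cdot)\big)(z).$$
By the Cauchy–Schwarz inequality, $h=(G(x,\cdot)G(y,\cdot))^{1/2}$ satisfies $Mh\ge0$. By Lemma 3.1, the derivative of $G(x,y)$ is nonnegative, and so is that of $V(x)$ for $z\neq x$. We conclude by integrating along the segment from $\rho'$ to $\rho$.

In general, extend $V[\rho']$ by a large constant $\tau$ on $\Lambda\setminus\Lambda'$. As $\tau\to\infty$, the inverse of the resulting operator tends to $G[\rho']\oplus0$. Let $\rho_\tau$ be its diagonal. Apply the first case to $\rho_\tau\le\rho+(\rho_\tau-\rho')1_{\Lambda'}$, and let $\tau\to\infty$. ∎

### 3.2 Interior estimates, proofs of Propositions 2.5, 2.6

Put $\Gamma_n(x,y)=n\,g([nx],[ny])$. By (1.1),
$$\Gamma_n\le C\Gamma,\qquad|\Gamma_n-\Gamma|(x,y)\le\frac C{|x-y|}\min\Big(1,\frac1{n|x-y|}\Big)\le\frac{Cn^{-1/4}}{|x-y|^{5/4}}.\tag{3.1}$$

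*Proof of Proposition 2.5.* Let $\chi\in C_c^\infty(U)$ equal $1$ near a compact $K$, and put $\chi_n=\chi(\cdot/n)$. For lattice points $x,y$ near $nK$, summation by parts gives
$$G_n(x,y)-g(x,y)=\sum_u\big(k_n(x,u)-\chi_n(u)g(x,u)W_n(u)\big)G_n(u,y),$$
$$k_n(x,u)=\sum_eJ(e)\big(\chi_n(u+e)-\chi_n(u)\big)g(x,u+e).$$
By (1.1) and Taylor's formula, $n^3k_n([nx],[nu])=k(x,u)+O(1/n)$ for $x\in K$. Here
$$k(x,\cdot)=\Gamma(x,\cdot)\Delta\chi+2\nabla\chi\cdot\nabla\Gamma(x,\cdot)$$
is smooth, and harmonic in $x$.

By (3.1), the functions $nG_n([n\,\cdot],[ny])$ are bounded in $L^2(\operatorname{supp}\chi)$, and $\Gamma_n(x,\cdot)\to\Gamma(x,\cdot)$ in this space uniformly in $x$. Also, $x\mapsto\Gamma(x,\cdot)$ is continuous with values in this space. So, up to a uniform $o(1)$, the functions $n(G_n-g)([nx],[ny])$ are bounded and equicontinuous in $x$, uniformly in $y$. By symmetry, the same holds in $y$.

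We extract a subsequence by the Arzelà–Ascoli theorem and weak compactness. Along it, $nG_n([n\,\cdot],[ny])\to G(\cdot,y)$ in $L^2_{loc}$, and for $x,y\in K$ we get
$$(G-\Gamma)(x,y)=\int\big(k(x,u)-\chi(u)\Gamma(x,u)W(u)\big)G(u,y)\,du.\tag{3.2}$$
Applying $-\Delta_x$ shows that $G$ is a fundamental solution. ∎

*Proof of Proposition 2.6.* By Green's formula, (3.2) holds for any fundamental solution. As above, it shows that $R=G-\Gamma$ is bounded and equicontinuous on compact sets.

Fix a ball $B\Subset U$, and put
$$S(x,y)=R(x,y)+\int_B\Gamma(x,u)V(u)\Gamma(u,y)\,du .$$
This function is symmetric and bounded on $B\times B$, and $-\Delta_xS=-V(x)R(x,y)$ is bounded. So, on a smaller ball, $S$ is bounded in $C^{1,1/2}$ in each variable, uniformly in the other one. By interpolation, $S$ is bounded in $C^{1,1/3}$ jointly.

Since the mass vanishes,
$$S(x,x)=\frac1{16\pi^2}\int_B\frac{V(u)\,du}{|x-u|^2}=\frac18(-\Delta)^{-1/2}(V1_B)(x).$$
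The right-hand side is therefore bounded on $\mathbb R^3$ and bounded in $C^{1,1/3}$ on the smaller ball. The operator $(-\Delta)^{1/2}$ maps $C^{1,1/3}_c$ to $C^{1/3}$, and its kernel is smooth off the diagonal and integrable at infinity. Hence $V$ is bounded in $C^{1/3}$ on a still smaller ball. ∎

### 3.3 Discretization of potentials, proofs of Lemma 2.7 and Proposition 2.8

Let $\dot H^1$ be the completion of $C_c^\infty(\mathbb R^3)$ for the norm $\|\nabla u\|_2$. The map $Iu=\langle\cdot\rangle^{-2}u$ is compact from $\dot H^1$ to $L^2$.

*Proof of Lemma 2.7.* The forms $q_\tau$ of $-\Delta+W^\tau$ increase with $\tau$. Suppose that none of them is coercive on $\dot H^1$. Then there are $u_\tau$ with $\|\nabla u_\tau\|_2=1$ and $q_\tau(u_\tau)\le1/\tau$. A weak limit $u$ vanishes outside $U$, so it belongs to $H^1_0(U)$. It satisfies $\int|\nabla u|^2+Wu^2\le0$, so $u=0$. By compactness of $I$, we get $q_\tau(u_\tau)\ge1-o(1)$, a contradiction.

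The forms $q_\tau$ increase to the Dirichlet form of $-\Delta+W$ on $U$. So the kernels $G^{W^\tau}-G_U^W\ge0$ decrease to $0$ as distributions. They solve the homogeneous equation in each variable, so the convergence is locally uniform by Harnack's inequality. ∎

*Proof of Proposition 2.8.* Write $W=w\langle\cdot\rangle^{-4}$ with $w$ bounded. Let $\mathcal H$ be the completion of the finitely supported functions on $\mathbb L$ for the form of $L$. Its reproducing kernel is $g$. Define $I_n:\mathcal H\to L^2(\mathbb R^3)$ by $I_nf=n^{1/2}\langle\cdot\rangle^{-2}f([n\,\cdot])$. Then the form of $L+W_n$ is represented on $\mathcal H$ by $1+I_n^*wI_n$, and that of $-\Delta+W$ is represented on $\dot H^1$ by $1+I^*wI$.

The operators $T_n=I_nI_n^*$ and $T=II^*$ have kernels $\langle u\rangle^{-2}\Gamma_n(u,v)\langle v\rangle^{-2}$ and $\langle u\rangle^{-2}\Gamma(u,v)\langle v\rangle^{-2}$. Put $\gamma_{n,x}=\langle\cdot\rangle^{-2}\Gamma_n(x,\cdot)$ and $\gamma_x=\langle\cdot\rangle^{-2}\Gamma(x,\cdot)$. For $0<a<3$, we have $\int|x-u|^{-a}\langle u\rangle^{-4}du\le C\langle x\rangle^{-a}$. With (3.1), this gives
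$$\|T_n-T\|_{HS}\le Cn^{-1/4},\qquad\langle x\rangle\|\gamma_x\|_2\le C,\qquad\langle x\rangle\|\gamma_{n,x}-\gamma_x\|_2\le Cn^{-1/4}.$$

The nonzero spectrum of $I_n^*wI_n$ is that of $wT_n$, and $wT_n\to wT$ in norm. So $1+I_n^*wI_n\ge c>0$ for large $n$, which is the first claim. The resolvent identity gives
$$n(G^{W_n}-g)([nx],[ny])=-\big\langle\gamma_{n,x},(1+wT_n)^{-1}w\,\gamma_{n,y}\big\rangle,$$
and the same formula without the index $n$ expresses $G^W-\Gamma$. The second claim follows from the three bounds above. ∎

## 4 Fourier analysis on layers

From now on, $\mathbb L=\mathbb Z^3$ and the interaction is between nearest neighbours. In Section 4.1, we reduce the half-space and the slab to Jacobi operators. We then prove Theorem 1.3 in Section 4.2 and Theorem 1.5 in Section 4.3.

### 4.1 The transverse Jacobi operator

Let $S$ be $\mathbb H$ or $\mathbb Z^2\times\{1,\dots,\ell\}$. Then $V_S$ is a function $V(z)\le0$ of $z=x_3$. Consider the operator
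$$Hf(z)=(2+V(z))f(z)-f(z-1)-f(z+1)$$
with Dirichlet conditions. Since $V_S\ge V_\Lambda$ for finite $\Lambda\subset S$, we have $L+V_S\ge0$. Testing on functions which vary slowly in the horizontal directions gives $H\ge0$.

Let $\psi_E$ solve the recursion $(H+E)\psi_E=0$ with $\psi_E(0)=0$ and $\psi_E(1)=1$. Then $\psi_E(z+1)=\det(H_{[1,z]}+E)$. The function $u=\psi_0$ is positive on the layers of $S$, and it is concave because $V\le0$. For a slab, $u(\ell+1)\ge0$. For $\mathbb H$, the function $u$ is nondecreasing.

For $p\in[-\pi,\pi]^2$, put $\varepsilon(p)=4-2\cos p_1-2\cos p_2$ and $d\nu=dp/(2\pi)^2$.

**Lemma 4.1.** *We have*
$$G_S(x,y)=\int e^{ip\cdot(x_1-y_1,\,x_2-y_2)}(H+\varepsilon(p))^{-1}(x_3,y_3)\,d\nu .$$
*For a slab, $H$ is positive definite.*

*Proof.* By the maximum principle, $(L+V_S+\delta)^{-1}\le G_S$ for $\delta>0$. Let $\delta\downarrow0$. Monotone convergence on the diagonal shows that the integral converges, which excludes a kernel of $H$ for a slab. It also shows that the integral is a nonnegative kernel $G'\le G_S$ with $(L+V_S)G'=\mathrm{Id}$.

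The function $(G_S-G')(\cdot,y)/u$ is harmonic for the conductances $u(x_3)u(x_3')$, with zero boundary values. It tends to $0$ at infinity since $G_S\le g$. So it vanishes. ∎

For $0\le E\le8$, let $t\in(0,1]$ solve $t+t^{-1}=2+E$, so that $1-t\asymp\sqrt E$. Put
$$r(z)=\frac{\psi_E(z)}{\psi_E(z+1)}=(H_{[1,z]}+E)^{-1}(z,z).$$
This quantity decreases with $E$ and with $V$. Comparing with $V=0$ and with $E=0$, we get
$$\frac1{r(z)}=2+E+V(z)-r(z-1),\qquad\frac{tz}{z+1}\le r(z)\le\frac{u(z)}{u(z+1)}.\tag{4.1}$$

**Lemma 4.2.** *Let $r_0,\dots,r_k>0$ satisfy $r_j^{-1}=2+E+v_j-r_{j-1}$. Suppose that $|v_j|\le Ck^{-2}$ and $t-C/k\le r_j\le1+C/k$. Then*
$$|r_k-t|\le\frac{C'}{k(1+k\sqrt E)},\qquad|r_k-r_{k-1}|\le\frac{C'}{k^2},$$
*where $C'$ depends only on $C$.*

*Proof.* The recursion can be written as $r_j-t=tr_j(r_{j-1}-t-v_j)$. Iterating it, we obtain
$$|r_k-t|\le C't^k(\sqrt E+k^{-1})+C'k^{-2}\sum_{i<k}t^i.$$
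This gives the first bound, and the same bound for $r_{k-1}$. For the second one, write $r_k-r_{k-1}=(tr_k-1)(r_{k-1}-t)-tr_kv_k$. ∎

### 4.2 A sum rule, a proof of Theorem 1.3

Let $S=\mathbb H$. Theorem 1.1 gives $z^2V(z)\to-\frac14$. Interpolate $u$ linearly. The concave functions $u(n\zeta)/u(n)$ lie between $\min(1,\zeta)$ and $\max(1,\zeta)$. Their subsequential limits are positive solutions of $4\zeta^2y''+y=0$ on $(0,\infty)$. These have the form $\sqrt\zeta\,(1+b\log\zeta)$, and positivity forces $b=0$. Thus
$$u(n\zeta)/u(n)\to\sqrt\zeta .\tag{4.2}$$

This determines the exponents. To exclude a slowly varying correction, we sum the gap equation over $n$ layers, which produces the determinant $u(n+1)=\det H_{[1,n]}$. Trace formulas for the continuum problem appear in [RD].

**Proposition 4.3.** *The sequence $u(n)/\sqrt n$ has a finite positive limit.*

*Proof.* For $E>0$, put $s(z)=(H_{[z,\infty)}+E)^{-1}(z,z)$. It satisfies the recursion in (4.1), run backwards. Comparing with $V=0$ and with the supersolution $u$, we get $t\le s(z)\le u(z)/u(z-1)\le z/(z-1)$. Lemma 4.2 then gives, for $z\ge2$,
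$$|r(z)-t|+|s(z)-t|\le\frac C{z(1+z\sqrt E)}.\tag{4.3}$$
Put $a(z,E)=(H+E)^{-1}(z,z)$ and $a_\infty(E)=(t^{-1}-t)^{-1}$. We have $a(z,E)^{-1}=2+E+V(z)-r(z-1)-s(z+1)$. So, for a large constant $K$,
$$a(z,E)=a_\infty(E)\Big(1+O\Big(\frac1{z^2E}\Big)\Big)\qquad\text{if }z^2E\ge K.\tag{4.4}$$

Let $\vartheta(E)dE$ be the law of $\varepsilon(p)$ under $\nu$. The density $\vartheta$ is smooth on $[0,1]$, and $\vartheta(0)>0$. By Lemma 4.1, both $a(z,\cdot)$ and $a_\infty$ have integral $\beta_c$ against $\vartheta$.

For $z\le n$, the kernels of $(H+E)^{-1}$ and $(H_{[1,n]}+E)^{-1}$ differ at $(z,z)$ by $a(n+1,E)\psi_E(z)^2/\psi_E(n+1)^2$. Also, $\partial_E\log t=-a_\infty$. Hence
$$\sum_{z\le n}\big(a(z,E)-a_\infty(E)\big)=D_n'(E)+b_n(E),$$
where
$$D_n(E)=\log\big(t^n\psi_E(n+1)\big)=\sum_{z\le n}\log\frac t{r(z)},\qquad b_n(E)=a(n+1,E)\sum_{z\le n}\frac{\psi_E(z)^2}{\psi_E(n+1)^2}.$$
We integrate this identity against $\vartheta$, and integrate by parts on $[0,1]$. Since $D_n(0)=\log u(n+1)$, we get
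$$\vartheta(0)\log u(n+1)=\int_0^1b_n\vartheta+\vartheta(1)D_n(1)-\int_0^1D_n\vartheta'+\int_1^8\sum_{z\le n}\big(a(z,\cdot)-a_\infty\big)\vartheta .\tag{4.5}$$
By (4.3), $D_n(E)$ converges for $E>0$, and $|D_n(E)|\le C(1+|\log E|)$. Together with (4.4), this shows that the last three terms of (4.5) converge. It remains to study $b_n$.

Suppose first that $n^2E\ge K$. We have $\psi_E(z)/\psi_E(n+1)=r(z)\cdots r(n)$. By (4.3), the factors with index at least $n/2$ equal $t(1+O(n^{-2}E^{-1/2}))$, and all factors are at most $1$. Summing the geometric series and using (4.4), we obtain
$$|b_n-b_\infty|\le\frac C{n^2E^2},\qquad b_\infty:=\frac{a_\infty t^2}{1-t^2}=\frac1{4E}+O(E^{-1/2}).\tag{4.6}$$

Now let $E=\lambda/n^2$. The ratio $y=\psi_E/u$ satisfies $y(1)=1$ and
$$y(z+1)-y(z)=\frac E{u(z)u(z+1)}\sum_{i\le z}u(i)^2y(i).\tag{4.7}$$
So $0\le y(z+1)-y(z)\le Ez\,y(z)$. For fixed $\lambda$, it follows from (4.2) and (4.7) that $y([n\zeta])$ converges locally uniformly to the solution of $(\zeta y')'=\lambda\zeta y$ with $y(0)=1$.

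By concavity of $u$, (4.7) also gives $\psi_E(j)\ge cEj^2\psi_E(n+1)$ for $j\ge4(n+1)$. Recall that $\psi_E$ is nondecreasing and that
$$a(z,E)=\psi_E(z)^2\sum_{j\ge z}\frac1{\psi_E(j)\psi_E(j+1)}.$$
We conclude that $n^{-2}b_n(\lambda/n^2)$ converges for each $\lambda>0$, and is bounded by $C(1+\lambda^{-1/2})$.

By this, (4.6) and dominated convergence in $\lambda$, the difference $\int_0^1b_n\vartheta-\int_{n^{-2}}^1b_\infty\vartheta$ converges. Therefore $\int_0^1b_n\vartheta-\frac12\vartheta(0)\log n$ converges, and (4.5) finishes the proof. ∎

*Proof of Theorem 1.3.* Let $h$ be the multiple of $u$ with $h(z)\sim\sqrt z$. The function
$$k(x,y)=\frac{G_{\mathbb H}(x,y)}{h(x_3)h(y_3)}$$
is positive, and harmonic in $x\ne y$ on the graph $\mathbb H$ with conductances $h(x_3)h(x_3')$.

This weighted graph has volume doubling, because $h$ is nondecreasing and $h(2z)\le2h(z)$. On any interval $[a,b]$, monotonicity of $h$ and the Cauchy–Schwarz inequality give
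$$\sum_{z=a}^b(\phi(z)-\phi(b))^2h(z)^2\le(b-a)^2\sum_{z=a}^{b-1}(\phi(z+1)-\phi(z))^2h(z)^2.$$
By tensorization, the scale-invariant Poincaré inequality holds on boxes.

By Delmotte [De], on a graph whose transition probabilities along edges are bounded below, doubling and the Poincaré inequality imply the scale-invariant Harnack inequality. Consequently, there is $\alpha>0$ such that moving $x$ or $y$ by at most $\delta|x-y|$, with $\delta$ small, changes $k(x,y)$ by a factor $1+O(\delta^\alpha)$.

Put $n=\lfloor|x-y|\rfloor$, and fix a large $M$. If $x_3\le Mn$, raise both points by $\lceil\delta n\rceil$, translate them horizontally, and apply Theorem 1.1. Letting $\delta\to0$, we get (1.3) in this range.

If $x_3>Mn$, then $G_{\mathbb H}(x,y)$ lies between $g(x,y)$ and the correlation in the half-space which starts $Mn$ layers below $x$. By Theorem 1.1 and (2.1), both sides of (1.3) then equal $\Gamma(x,y)(1+O(M^{-2})+o(1))$. We let $M\to\infty$. ∎

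### 4.3 Inserting a layer, a proof of Theorem 1.5

For a potential $v$ on $\{1,\dots,\ell\}$ whose Jacobi operator $H[v]$ is positive definite, put
$$\Phi_\ell(v)=\beta_c\sum_z(6+v(z))-\int\log\det(H[v]+\varepsilon(p))\,d\nu-\ell(1+\log\beta_c).$$
Let $V_\ell$ be the potential of the slab $S$ of thickness $\ell$. We use Szegő's first limit theorem for block Toeplitz matrices with a continuous positive definite symbol. Applied to (A.2), it bounds the upper limit defining $2f(\ell)$ by $\Phi_\ell(v)$. Applied to (A.1), with the restriction of $G_S$ as a competitor, it bounds the lower limit from below by $\Phi_\ell(V_\ell)$, in view of Lemma 4.1. Thus $f(\ell)$ exists, and
$$2f(\ell)=\min_v\Phi_\ell(v)=\Phi_\ell(V_\ell).\tag{4.8}$$

Let $z=\lceil\ell/2\rceil$ and $a(E)=(H+E)^{-1}(z,z)$, where $H=H[V_\ell]$.

**Lemma 4.4.** *We have $a(0)\le C\ell$, and $\ell^{-1}a(\varepsilon(p/\ell))\to A(|p|)$ for all $p\in\mathbb R^2$.*

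*Proof.* Let $a_0$ be the analogue of $a$ for the zero potential. Then $a_0\le a$ and $a_0\le\ell$. By Lemma 4.1, (1.1) and the strong Markov property, $\int(a-a_0)(\varepsilon(p))\,d\nu\le C/\ell$. Hence
$$\int_{|p|\le1/\ell}a(\varepsilon(p))\,d\nu\le C/\ell.\tag{4.9}$$

Let $\lambda_1>0$ be the lowest eigenvalue of $H$. The normalized ground state is positive and concave, so its square at $z$ is at least $c/\ell$. Thus $a(E)\ge c\ell^{-1}(\lambda_1+E)^{-1}$, and (4.9) gives $\lambda_1\ge c\ell^{-2}$. Since $a(E)\ge a(0)\lambda_1/(\lambda_1+E)$, another application of (4.9) gives $a(0)\le C\ell$.

As $|a'|\le a(0)/\lambda_1$, the functions $\lambda\mapsto\ell^{-1}a(\lambda/\ell^2)$ are uniformly bounded and uniformly Lipschitz. By Lemma 4.1, $\ell^{-1}a(\varepsilon(p/\ell))$ is the Fourier transform of the rescaled correlation in the middle layer. By Theorem 1.1 and the bound $G_S\le g$, it tends to $A(|p|)$ as a distribution. By equicontinuity, it converges pointwise. ∎

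*Proof of Theorem 1.5.* Cut a Jacobi operator into two positive definite blocks. Let $r_-$, $r_+$ be the diagonal entries of their resolvents at the two sites adjacent to the cut. Up to the determinants of the blocks, $\det(H+E)$ equals $1-r_-r_+$. If we insert a site with zero potential at the cut, it becomes $2+E-r_--r_+$. We have the identity
$$t(2+E-r_--r_+)=(1-r_-r_+)(1+X),\qquad X:=\frac{(r_--t)(r_+-t)}{1-r_-r_+}.\tag{4.10}$$
Define $2f_b=6\beta_c-1-\log\beta_c+\int\log t\,d\nu$, where $E=\varepsilon(p)$. Provided that both operators are positive definite, the insertion changes $\Phi$ by
$$2f_b-\int\log(1+X)\,d\nu.\tag{4.11}$$

We use two cuts of the slab of thickness $\ell$. In the first, we insert a layer between $z$ and $z+1$. In the second, we remove the layer $z$. By the reflection symmetry of $V_\ell$, in both cases $r_\pm$ are among the numbers $r(j)$ with $|j-\ell/2|\le2$.

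By (4.1), the concavity of $u$ and Corollary 2.2b), Lemma 4.2 applies on $[\ell/4,j]$. So these numbers agree up to $O(\ell^{-2})$, and $\delta:=r(z)-t$ satisfies $|\delta|\le C\ell^{-1}(1+\ell\sqrt E)^{-1}$. Since $a^{-1}=2+E+V_\ell(z)-r(z-1)-r(\ell-z)$, we get from (4.10)
$$a^{-1}=t^{-1}-t-2\delta+O(\ell^{-2}),\qquad1-r_-r_+=t\,a^{-1}+O(\ell^{-2}).\tag{4.12}$$
The first identity and Lemma 4.4 give $a^{-1}\ge c(\ell^{-1}+\sqrt E)$. Consequently, for large $\ell$,
$$1-r_-r_+\ge c(\ell^{-1}+\sqrt E),\qquad|X|\le\frac C{\ell(1+\ell\sqrt E)^3}.$$
In particular, both operations preserve positive definiteness.

Now put $E=\varepsilon(p/\ell)$. By (4.12) and Lemma 4.4, $A$ is positive and bounded, and
$$\ell\delta\to|p|-\frac1{2A},\qquad\ell X\to\frac{(1-2|p|A)^2}{4A}.$$
By dominated convergence, $\Delta_C$ is finite, and for both cuts
$$\ell^3\int\log(1+X)\,d\nu\to-4\Delta_C.\tag{4.13}$$
Since $A$ is bounded, $2pA(p)<1$ for small $p$, so $\Delta_C<0$.

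By (4.8), (4.11) and (4.13), the insertion gives
$$2f(\ell+1)\le2f(\ell)+2f_b+(4\Delta_C+o(1))\ell^{-3}.$$
Before removing the layer $z$, we replace $V_\ell(z)\le0$ by $0$. Since $\int a\,d\nu=\beta_c$, this changes $\Phi_\ell$ by
$$\int\Big(|V_\ell(z)|a-\log\big(1+|V_\ell(z)|a\big)\Big)d\nu\le\frac{V_\ell(z)^2}2\int a^2\,d\nu=O(\ell^{-4}\log\ell).$$
The removal then gives
$$2f(\ell-1)\le2f(\ell)-2f_b-(4\Delta_C+o(1))\ell^{-3}.$$
The two inequalities prove the first expansion in Theorem 1.5, and summation gives the second. ∎

## Appendix A: the limit of infinite spin dimension

For completeness, we recall the derivation of (1.2), cf. [Kn]. Let $\Lambda$ be finite, and view $J$ as a matrix on $\Lambda$.

For $N>|\Lambda|$, the Gram matrix $C$ of independent uniform spins has density proportional to $(\det C)^{(N-|\Lambda|-1)/2}$ on the positive definite matrices with unit diagonal. By Laplace's method,
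$$2F(\Lambda)=\max\big\{\log\det G+\operatorname{Tr}(JG)\big\}-|\Lambda|\log\beta_c,\tag{A.1}$$
where $G=\beta_cC$ runs over the positive definite matrices with diagonal $\beta_c$. Under the Gibbs measure, $\beta_cC$ concentrates at the maximizer.

For any positive diagonal $\rho$, the functional in braces is strictly concave and tends to $-\infty$ at the boundary. So it has a unique critical point, characterized by the condition that $G^{-1}+J$ is diagonal. This proves (1.2), and the existence and uniqueness of $V[\rho]$. Smoothness follows from the inverse function theorem, since the differential of $V\mapsto\rho$ is the negative definite matrix $-(G(x,y)^2)$.

Finally, $\log\det G+\log\det M\le\operatorname{Tr}(MG)-|\Lambda|$ for positive definite $M$. Taking $M=L+v$, we obtain
$$2F(\Lambda)\le\beta_c\sum_{x\in\Lambda}(|J|+v(x))-\log\det(L+v)-|\Lambda|(1+\log\beta_c).\tag{A.2}$$
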